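\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{rem}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Entire solutions of quasilinear flows with a convex forcing term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Convexity and complete classification of the entire solutions with bounded gradient of $u_t=\tr(a(Du)D^2u)+H(Du)$, for arbitrary $a>0$ and $D^2H>0$: they are parametrized by probability measures. This describes all the Lipschitz travelling graphs of the forced mean curvature motion, the uniformly spacelike downward solitons of the mean curvature flow in Minkowski space, and the bounded entire solutions of viscous conservation laws with convex flux.
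\end{abstract}

\maketitle

\noindent{\it Keywords: entire solution, forced mean curvature flow, viscous Hamilton--Jacobi equation, viscous conservation law.}

\noindent{\it 2020 Mathematics Subject Classification:} 35B08, 35K59, 35J62, 53E10.

\section{Introduction}
Let $\cP\subset\R^n$, $n\geq1$, be open and convex. Let $a$ be a smooth map from $\cP$ to the positive definite symmetric matrices, and let $H:\cP\to\R$ be smooth with $D^2H>0$. We study the equation
\begin{equation}\label{flow}
u_t=\tr\big(a(Du)D^2u\big)+H(Du),
\end{equation}
where $D$ denotes differentiation in $x\in\R^n$. For a constant $c_0>0$, the forced mean curvature flows of a graph in Euclidean space and in Minkowski space,
\begin{align}
u_t&=\sqrt{1+|Du|^2}\,\Big(\dv\frac{Du}{\sqrt{1+|Du|^2}}+c_0\Big),\label{euclid}\\
u_t&=\sqrt{1-|Du|^2}\,\Big(\dv\frac{Du}{\sqrt{1-|Du|^2}}-c_0\Big),\label{mink}
\end{align}
are of this form, with $\cP=\R^n$ and $\cP=\{|p|<1\}$ respectively. So is the equation for the potential of the viscous conservation law
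\begin{equation}\label{law}
v_t+f(v)_x=\big(d(v)v_x\big)_x,
\end{equation}
where $f,d:\R\to\R$ are smooth, $f''>0$ and $d>0$.

An \emph{entire solution} will mean a smooth solution of \eqref{flow} on $\R^n\times\R$ such that $Du$ stays in a compact subset of $\cP$. The simplest ones are
$$\ell_\xi(x,t)=x\cdot\xi+tH(\xi),\qquad\xi\in\cP.$$
If $a=I$ and $H(p)=|p|^2$, then $e^u$ solves the heat equation, and by Widder's representation \cite{Wi,LZ} the entire solutions vanishing at the origin are the functions
\begin{equation}\label{HC}
u=\log\int e^{\ell_\xi}\,d\omega(\xi),
\end{equation}
where $\omega$ is a compactly supported probability measure. This Hopf--Cole transform does not exist in general. It is not even available near a given slope $\xi$, since $a(\xi)$ and $D^2H(\xi)$ need not be proportional. We show that the classification by measures nevertheless always holds.

One step of the proof has a parallel in Bayard's paper \cite{Ba} on the downward solitons of the scalar curvature flow in Minkowski space. There the curvature equals a gap $C-\nu$, where $\nu=(1-|Du|^2)^{-1/2}$. This gap is a supersolution of the linearized equation, with a source quadratic in the second fundamental form, and Bayard uses this to keep the curvature away from zero. For \eqref{flow} the linearized operator and the gap are
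\begin{gather}
\cL w=-w_t+\tr\big(a(Du)D^2w\big)+b\cdot Dw,\qquad b_k=\partial_kH(Du)+\tr\big(\partial_ka(Du)D^2u\big),\label{lin}\\
q=u_t-H(Du)=\tr\big(a(Du)D^2u\big).\notag
\end{gather}
We use the same two roles of the gap to bound it from above. They give $\cL q\leq-cq^2$, so that $Du$ settles at a universal rate along the backward diffusion of $\cL$. The law of its limit is our invariant.

\begin{thm}\label{th1}
Let $u$ be an entire solution. There is a probability measure $\omega_u$, compactly supported in $\cP$, with the following property. If $\phi\in C^\infty(\cP)$ and $w^s$ is the bounded solution of $\cL w^s=0$ in $\{t>-s\}$ equal to $\phi(Du)$ at $t=-s$, then
$$\lim_{s\to+\infty}w^s(0,0)=\int\phi\,d\omega_u.$$
Moreover $u$ is convex in $(x,t)$, and
\begin{equation}\label{blowdown}
\lim_{\lambda\to+\infty}\frac{u(\lambda x,\lambda t)}{\lambda}=\max_{\xi\in\supp\omega_u}\ell_\xi(x,t).
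\end{equation}
\end{thm}

We call $\omega_u$ the \emph{measure at infinity} of $u$; for \eqref{HC} it is $\omega$. If $K\subset\cP$ is compact and convex, let $\cS_K$ be the set of entire solutions with $Du\in K$ and $u(0,0)=0$, with the topology of locally uniform convergence. Measures carry the weak topology. Our main result is the following.

\begin{thm}\label{th2}
For every probability measure $\omega$ compactly supported in $\cP$ there is exactly one entire solution $u$ with $u(0,0)=0$ and $\omega_u=\omega$. For each $K$, the map $u\mapsto\omega_u$ is a homeomorphism from $\cS_K$ onto the set of probability measures on $K$. Furthermore:
\begin{enumerate}
\item[(i)] for $V\in\R^n$ and $\gamma\in\R$, we have $u_t\equiv V\cdot Du+\gamma$ if and only if $H(\xi)=V\cdot\xi+\gamma$ on $\supp\omega$;
\item[(ii)] if $\supp\omega$ is finite, then $u-\max_{\xi\in\supp\omega}\ell_\xi$ is bounded.
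\end{enumerate}
\end{thm}

Time-independent solutions give an elliptic statement, in which the right-hand side need not be concave.

\begin{thm}\label{th3}
Let $\Omega$ be a smooth, bounded, uniformly convex domain with $\overline\Omega\subset\cP$. Let $\psi\in C^\infty(\cP)$ be positive in $\Omega$ and negative outside $\overline\Omega$, with $D\psi\neq0$ on $\partial\Omega$. Consider the solutions $u:\R^n\to\R$ of
\begin{equation}\label{ell}
\tr\big(a(Du)D^2u\big)=\psi(Du),\qquad u(0)=0,
\end{equation}
whose gradient stays in a compact subset of $\cP$. They are convex, and they form a space homeomorphic to that of the probability measures on $\partial\Omega$. The solution attached to $\omega$ satisfies $u(x)=\max_{\xi\in\supp\omega}x\cdot\xi+o(|x|)$ at infinity.
\end{thm}

For the three examples above we obtain:

\begin{cor}\label{cor}
{\rm 1.} Let $\gamma>c_0$. The Lipschitz travelling graphs $u(x)+\gamma t$ of \eqref{euclid} are convex. Modulo constants, they are in bijection with the probability measures on the sphere of radius $\sqrt{\gamma^2/c_0^2-1}$.

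{\rm 2.} Let $c_0>1$. The downward solitons $u(x)-t$ of \eqref{mink} with $\sup|Du|<1$ are, modulo constants, in bijection with the probability measures on the sphere of radius $\sqrt{1-1/c_0^2}$.

{\rm 3.} The bounded solutions of \eqref{law} on $\R\times\R$ are non-increasing in $x$, and are in bijection with the compactly supported probability measures on $\R$. Dirac masses give the constants, and measures with two-point support give the viscous shocks.
\end{cor}

Describing the travelling graphs of \eqref{euclid} is the problem studied by Monneau, Roquejoffre and Roussier-Michon \cite{MRR}, who work with $-u$. They obtain one solution for each admissible asymptotic cone. They have sharper results when there are finitely many facets, and for special measures when $n=2$. Corollary \ref{cor} gives all the Lipschitz solutions in every dimension: those with a given cone correspond to the measures with a given support. For \eqref{mink}, Spruck and Xiao \cite{SX} proved convexity and constructed the solitons that differ from the radial one by a smooth function on the sphere at infinity. For \eqref{law}, Gallay and Scheel \cite{GS} parametrized the bounded entire solutions of Burgers' equation by means of \eqref{HC}. As far as we know, the classification was open for \eqref{euclid} and \eqref{mink} when $n\geq2$, and for a general convex flux in \eqref{law}.

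\begin{rem}
1. In parts 1 and 2 of Corollary \ref{cor} the gradient bound is automatic if the mean curvature is non-negative, by the equation. In general it is a hypothesis.
\\2. An ancient solution with gradient in a compact subset of $\cP$ extends to an entire one (Proposition \ref{pde}), so these are classified as well. Theorem \ref{th2} also describes all the possible local limits, as $t\to+\infty$ and modulo constants, of a solution of the Cauchy problem with such a gradient bound.
\\3. No symmetry is assumed. Theorem \ref{th3} thus applies to anisotropic mean curvature, and to graphs whose mean curvature is a prescribed function of the normal.
\\4. The fully nonlinear flows of \cite{Ba,RWX} are not covered, because their linearizations need not be uniformly parabolic.
\end{rem}

We add a few words on related work and on the origin of our tools. The flow \eqref{mink} was studied in \cite{Aa}, and Liouville theorems under sublinear growth for $u_t=\Delta u+|Du|^p$ appear in \cite{SZ}. Entire solutions indexed by measures were constructed for the KPP equation in \cite{HN}; see \cite{Wa,GW} for bistable fronts. Our diffusion is the probabilistic form of Evans' adjoint method \cite{Ev}, and for \eqref{HC} it is the Doob transform underlying stochastic localization \cite{El}. The random displacement of Section \ref{sec3} is in the spirit of Krylov's quasiderivatives \cite{Kr}, and plays the part of the convex envelope in \cite{ALL}. Determining a solution by a terminal law is suggested by stochastic transport duality \cite{MT}. Lemma \ref{fatou} adapts the classical passage from Brownian to non-tangential limits \cite{Br}. Barriers made of sums of exponentials appear in \cite{MRR,GW}.

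Section \ref{sec2} constructs the measure at infinity. Section \ref{sec3} contains a comparison lemma and the proof of Theorem \ref{th1}. Theorem \ref{th2} is proved in Section \ref{sec4}, and its applications in Section \ref{sec5}. Two standard facts are recalled in an appendix.

\section{The measure at infinity}\label{sec2}
Fix a compact convex set $K\subset\cP$. In Sections \ref{sec2}--\ref{sec4} all solutions have their gradient in $K$, and $c,C$ denote positive constants depending only on $n,K,a,H$. By Proposition \ref{pde}, all derivatives of order at least one of an entire solution are bounded by such constants. Hence $\cS_K$ is compact, and convergence in $\cS_K$ is smooth on compact sets. For $p,p'\in K$ we set
$$B(p',p)=H(p')-H(p)-DH(p)\cdot(p'-p),$$
so that $c|p'-p|^2\leq B(p',p)\leq C|p'-p|^2$.

\subsection{The decay of the gap}
Let $u$ be an entire solution. Differentiating \eqref{flow} gives $\cL u_t=0$ and $\cL(Du)=0$. Therefore
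\begin{equation}\label{gap}
\cL q=-\tr\big(D^2H(Du)\,D^2u\,a(Du)\,D^2u\big)\leq-c|D^2u|^2\leq-cq^2,
\end{equation}
where the last step uses $q=\tr(a(Du)D^2u)$. Let $W$ be a Brownian motion in $\R^n$ with filtration $(\cF_s)$, and let $X$ solve
$$dX_s=b\,ds+\sigma\,dW_s,\qquad X_0=0,\qquad\sigma=\sqrt{2a(Du)},$$
with coefficients evaluated at $(X_s,-s)$. They are bounded and Lipschitz. By It\^o's formula the drift of $w(X_s,-s)$ is $\cL w$. By Proposition \ref{support}, the law of $X_s$ has full support for each $s>0$. We write $P_s$, $M_s$, $q_s$ for the values of $Du$, $D^2u$, $q$ at $(X_s,-s)$.

\begin{lem}\label{basic}
Almost surely $q_s\to0$ and $P_s$ converges to a random point $\xi\in K$. We have
\begin{equation}\label{mart}
(Du,u_t)(X_s,-s)=\E\big[(\xi,H(\xi))\,|\,\cF_s\big].
\end{equation}
Moreover $q\geq0$ on $\R^n\times\R$, and
\begin{gather}
\E\int_0^\infty|M_s|^2ds\leq C,\qquad\E\,q_s+\E|P_s-\xi|^2\leq\frac{C}{1+s},\label{decay}\\
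\E|X_s-sDH(\xi)|^2\leq Cs.\label{position}
\end{gather}
\end{lem}
\begin{proof}
Both $P_s$ and $u_t(X_s,-s)$ are bounded martingales, so they converge, and so does $q_s$. Since $dP=M\sigma\,dW$, the first bound in \eqref{decay} holds. As $|q_s|\leq C|M_s|$, the limit of $q_s$ is $0$. Hence $u_t(X_s,-s)\to H(\xi)$, which proves \eqref{mart}. It follows that
\begin{equation}\label{variance}
q_s=\E\big[B(\xi,P_s)\,|\,\cF_s\big]\geq c\,\E\big[|\xi-P_s|^2\,|\,\cF_s\big].
\end{equation}
In particular $q(0,0)\geq0$, and by translation $q\geq0$ everywhere. By \eqref{gap}, $m(s)=\E q_s$ satisfies $m'\leq-cm^2$, so $m(s)\leq C/(1+s)$. With \eqref{variance} this completes \eqref{decay}. Finally $b=DH(Du)+O(|D^2u|)$, so
$$|X_s-sDH(\xi)|\leq C\int_0^s\big(|P_r-\xi|+|M_r|\big)dr+\Big|\int_0^s\sigma\,dW\Big|.$$
By \eqref{decay}, each term has $L^2$ norm at most $C\sqrt s$.
\end{proof}

\subsection{First properties}
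We define $\omega_u$ as the law of $\xi$. With the notation of Theorem \ref{th1} we have $w^s(0,0)=\E\phi(P_s)$, so that
\begin{equation}\label{rate}
\Big|w^s(0,0)-\int\phi\,d\omega_u\Big|\leq\frac{C\sup_K|D\phi|}{\sqrt{1+s}}.
\end{equation}
This proves the first assertion of that theorem.

\begin{lem}\label{cont}
The map $u\mapsto\omega_u$ is continuous on $\cS_K$.
\end{lem}
\begin{proof}
For fixed $s$, $\E\phi(P_s)$ depends continuously on $u$, because the coefficients of the stochastic equation are uniformly Lipschitz and converge locally uniformly with $u$. The bound \eqref{rate} is uniform in $u$.
\end{proof}

\begin{lem}\label{hull}
The range of $(Du,u_t)$ and the set $\{(\xi,H(\xi)):\xi\in\supp\omega_u\}$ have the same closed convex hull.
\end{lem}
\begin{proof}
Let $L$ be an affine function on $\R^{n+1}$. Then $w=L(Du,u_t)$ is a bounded solution of $\cL w=0$. If $w\geq0$, letting $s\to\infty$ in $w(X_s,-s)$ shows that $L(\xi,H(\xi))\geq0$ on $\supp\omega_u$. Conversely, if the latter holds, \eqref{mart} gives $w(X_s,-s)\geq0$ almost surely. As $X_s$ has full support, $w\geq0$ for $t<0$, and then everywhere by the maximum principle.
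\end{proof}

\begin{lem}\label{affine}
If $q(x_j,t_j)\to0$, a subsequence of $u(x_j+\cdot,t_j+\cdot)-u(x_j,t_j)$ converges in $\cS_K$ to an affine function.
\end{lem}
\begin{proof}
The gap of a limit vanishes at the origin. By \eqref{variance} its measure is a Dirac mass, and Lemma \ref{hull} shows that it is affine.
\end{proof}

\section{Convexity: proof of Theorem \ref{th1}}\label{sec3}
\subsection{Comparison of two solutions}
Let $u,v$ be entire solutions and let $X$ be the diffusion of $u$. If $a$ is constant, the convexity of $H$ makes $(v-u)(X_s,-s)$ a supermartingale. In general there is an additional term with no sign. We remove it by evaluating $v$ at a displaced point $X_s+z_s$. Omitting the index $s$, put
\begin{gather*}
P'=Dv(X+z,-s),\qquad M'=D^2v(X+z,-s),\\
\pi=P'-P,\qquad N=M'-M,\qquad A=a(P')-a(P),\qquad g=|\pi|^2+|N|^2,
\end{gather*}
and write $a$ for $a(P)$. Given $z_0\in\R^n$, let $z$ solve
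$$dz=\Gamma\sigma\,dW+\beta\,ds,\qquad\Gamma=\tfrac12(A-\kappa N)a^{-1},\qquad\beta=-\Lambda\big(|M|^2+|M'|^2\big)\pi,$$
where $\kappa,\Lambda>0$ are constants. The system for $(X,z)$ has bounded Lipschitz coefficients. Finally set
$$Z_s=v(X_s+z_s,-s)-u(X_s,-s)-P_s\cdot z_s,\qquad G(s)=\E\int_0^sg\,dr.$$

\begin{lem}\label{twist}
We can choose $\kappa$ and $\Lambda$, depending only on $n,K,a,H$, so that
\begin{gather}
\E Z_s\leq Z_0-cG(s),\label{super}\\
\E|z_s-z_0|\leq C(1+G(s)),\qquad\E|z_s-z_0|^2\leq C(1+s)G(s).\label{zbound}
\end{gather}
If $G(\infty)<\infty$, then $z_s$ and $Z_s$ converge almost surely and in $L^1$.
\end{lem}
\begin{proof}
By It\^o's formula and \eqref{flow}, the drifts of $v(X+z,-s)$, $u(X,-s)$ and $P\cdot z$ are respectively
\begin{gather*}
-H(P')-\tr(AM')+P'\cdot(b+\beta)+2\tr(M'a\Gamma^T)+\tr(M'\Gamma a\Gamma^T),\\
-H(P)+P\cdot b,\qquad\qquad P\cdot\beta+2\tr(Ma\Gamma^T).
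\end{gather*}
We have $\pi\cdot b=DH(P)\cdot\pi+\tr(da_P(\pi)M)$ and $2\tr(Na\Gamma^T)=\tr(AN)-\kappa|N|^2$. The drift of $Z$ is therefore
$$\Theta=-B(P',P)-\kappa|N|^2+\tr\big((da_P(\pi)-A)M\big)+\tr(M'\Gamma a\Gamma^T)+\pi\cdot\beta.$$
Now $|da_P(\pi)-A|\leq C|\pi|^2$, $|\Gamma|\leq C(|\pi|+\kappa|N|)$ and $|M'|\leq C$. So, with $c_1,C_1$ independent of $\kappa$ and $\Lambda$,
$$\Theta\leq-c_1|\pi|^2-(\kappa-C_1\kappa^2)|N|^2+\Big(C_1(|M|+|M'|)-\Lambda(|M|^2+|M'|^2)\Big)|\pi|^2.$$
Taking $\kappa=1/(2C_1)$ and $\Lambda=C_1^2/c_1$ we get $-Cg\leq\Theta\leq-cg$. The martingale part of $Z$ is square integrable on bounded intervals, and \eqref{super} follows.

Next, we have
$$|\Gamma|^2\leq Cg,\qquad|\beta|\leq C(|M|^2+g),\qquad|\beta|^2\leq Cg.$$
The first two bounds and \eqref{decay} give the first inequality in \eqref{zbound}. The first and the third give the second one.

Suppose that $G(\infty)<\infty$. Then $z$ is the sum of a martingale bounded in $L^2$ and of a process of integrable variation. The same is true of $Z+P\cdot z=v(X+z,-s)-u(X,-s)$. Indeed its martingale part is $\int(\pi+\Gamma^TP')\cdot\sigma\,dW$, and its drift $\Theta+P\cdot\beta+2\tr(Ma\Gamma^T)$ is bounded by $C(g+|M|^2)$. Both processes thus converge almost surely and in $L^1$. Since $P$ is bounded and converges, so does $Z$.
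\end{proof}

\subsection{A rough convexity estimate}
\begin{lem}\label{rough}
For all $x,y,t$ we have $u(x+y,t)-u(x,t)-Du(x,t)\cdot y\geq-C|y|^{2/3}$.
\end{lem}
\begin{proof}
We may take $(x,t)=(0,0)$ and $y\neq0$. For $S>0$ let
$$Y_s=y+\int_0^s\Big(DH(P_r)-\frac yS\Big)dr,\qquad p'=Du(Y_s,-s).$$
Since $q\geq0$,
\begin{align*}
\frac d{ds}u(Y_s,-s)&\leq-H(p')+p'\cdot\Big(DH(P)-\frac yS\Big)\\
&=-H(P)+P\cdot DH(P)-\frac{P\cdot y}S-B(p',P)-\frac{(p'-P)\cdot y}S.
\end{align*}
The last two terms add up to at most $C|y|^2/S^2$. The drift of $u(X_s,-s)$ is $-H(P)+P\cdot DH(P)+O(|M|)$. Also $\E P_s=Du(0,0)$ and $\E\int_0^S|M|\leq C\sqrt S$. Therefore
$$\E\big[u(Y_S,-S)-u(X_S,-S)\big]\leq u(y,0)-u(0,0)-Du(0,0)\cdot y+C\frac{|y|^2}S+C\sqrt S.$$
Since $X_S-Y_S=\int_0^S\sigma\,dW+\int_0^SO(|M|)\,ds$, the left-hand side is at least $-C\sqrt S$. We conclude by taking $S=|y|^{4/3}$.
\end{proof}

\subsection{End of the proof}
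Fix $(y,\tau)\in\R^n\times\R$, and apply Lemma \ref{twist} with $v=u(\cdot,\cdot+\tau)$ and $z_0=y$. By Lemma \ref{rough}, $Z_s\geq-C|z_s|^{2/3}-C|\tau|$. Then \eqref{super} and \eqref{zbound} give
$$cG(s)\leq Z_0+C|\tau|+C\big(1+|y|+G(s)\big)^{2/3},$$
so $G(\infty)<\infty$. Almost surely $z_s$ is then bounded and $q_s\to0$. By Lemma \ref{affine}, $Z_s-\tau u_t(X_s,-s)\to0$, that is, $Z_\infty=\tau H(\xi)$. Now \eqref{super} and \eqref{mart} yield
$$u(y,\tau)-u(0,0)-Du(0,0)\cdot y=Z_0\geq\E Z_\infty=\tau u_t(0,0).$$
The same holds at every point by translation, so $u$ is convex in $(x,t)$. The blow-down of a convex Lipschitz function is the support function of the range of its gradient. Thus \eqref{blowdown} follows from Lemma \ref{hull}, and Theorem \ref{th1} is proved.

\section{Solutions of prescribed measure at infinity: proof of Theorem \ref{th2}}\label{sec4}
\subsection{Outline}
We shall establish two facts.

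\begin{prop}\label{exist}
Every probability measure with finite support $F\subset K$ is the measure of some $u\in\cS_K$ for which $u-\max_{\xi\in F}\ell_\xi$ is bounded.
\end{prop}

\begin{prop}\label{unique}
If $u,v\in\cS_K$ and $\omega_u=\omega_v$, then $u=v$.
\end{prop}

They imply the theorem. Indeed, by Lemma \ref{cont} the image of the compact set $\cS_K$ under $u\mapsto\omega_u$ is closed. By Proposition \ref{exist} it is dense in the probability measures on $K$, and by Proposition \ref{unique} the map is injective. It is thus a homeomorphism. As $K$ is arbitrary, existence and uniqueness follow. Assertion (i) is a case of Lemma \ref{hull}, and (ii) is contained in Proposition \ref{exist}.

\subsection{Barriers and proof of Proposition \ref{exist}}
As in \cite{Ba}, we solve approximate problems between barriers built from a family of explicit solutions. Let $F=\{\xi_1,\dots,\xi_k\}$. For $\theta\in\R^k$ and $\lambda>0$ put
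$$\Psi_\lambda=\frac1\lambda\log\sum_je^{\lambda(\ell_{\xi_j}+\theta_j)}.$$
Let $\langle\cdot\rangle$ denote the average over $F$ with weights proportional to the terms of this sum, and let $\Sigma$ be the covariance matrix of $\xi$ for these weights. Then
$$D\Psi_\lambda=\langle\xi\rangle,\qquad D^2\Psi_\lambda=\lambda\Sigma,\qquad\partial_t\Psi_\lambda-H(D\Psi_\lambda)=\big\langle B(\xi,\langle\xi\rangle)\big\rangle.$$
The last quantity and $\tr(a\Sigma)$ both lie between $c\tr\Sigma$ and $C\tr\Sigma$. So there are $\lambda_1<\lambda_2$, independent of $\theta$, such that $\overline u=\Psi_{\lambda_1}$ is a supersolution and $\underline u=\Psi_{\lambda_2}$ is a subsolution. Moreover
\begin{equation}\label{barriers}
\max_j(\ell_{\xi_j}+\theta_j)\leq\underline u\leq\overline u\leq\max_j(\ell_{\xi_j}+\theta_j)+\frac{\log k}{\lambda_1}.
\end{equation}
Let $u^T$ solve \eqref{flow} for $t>-T$, with $u^T=\underline u$ at $t=-T$. By Proposition \ref{pde}, $Du^T\in K$ and $\underline u\leq u^T\leq\overline u$, and $u^T$ is non-decreasing in $T$. It converges to an entire solution $u_\theta$ lying between the barriers. By comparison, $|u_\theta-u_{\theta'}|\leq\max_j|\theta_j-\theta'_j|$.

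We use the following observation. \emph{If $u$ is an entire solution and $u-\max_{j\in I}\ell_{\xi_j}$ is bounded, then $\supp\omega_u\subset\{\xi_j\}_{j\in I}$.} Indeed, by \eqref{blowdown}, for $\xi\in\supp\omega_u$ the point $(\xi,H(\xi))$ is a convex combination of the points $(\xi_j,H(\xi_j))$, $j\in I$. As $H$ is strictly convex, it is one of them.

Thus the measure of $u_\theta$ is $\sum_jm_j(\theta)\delta_{\xi_j}$, and $m=(m_j)$ is continuous by Lemma \ref{cont}. We claim that
\begin{equation}\label{face}
\sup\big\{m_j(\theta):\ \textstyle\max_i\theta_i=0,\ \theta_j\leq-R\big\}\to0\qquad\text{as }R\to+\infty.
\end{equation}
Take a sequence of such $\theta$ with $\theta_j\to-\infty$. After extraction it converges in $[-\infty,0]^k$ and $u_\theta$ converges to an entire solution $u$. By \eqref{barriers}, $u-\max_{i\in I}\ell_{\xi_i}$ is bounded, where $I$ indexes the finite limits. Since $j\notin I$, the observation and Lemma \ref{cont} give $m_j(\theta)\to0$, as claimed.

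Let $m^*=(m^*_j)$ be the prescribed positive masses. Choose $R>0$ such that the supremum in \eqref{face} is less than $m_j^*$ for every $j$. Let $\Pi$ be the projection onto the cube $[-R,0]^k$. By Brouwer's theorem, $\theta\mapsto\Pi(\theta+m^*-m(\theta))$ has a fixed point $\theta$. Suppose that $m(\theta)\neq m^*$. Then $m_i(\theta)<m_i^*$ for some $i$, and $m_j(\theta)>m_j^*$ for some $j$. The fixed point equation forces $\theta_i=0$ and $\theta_j=-R$, against the choice of $R$. Hence $u_\theta-u_\theta(0,0)$ is the required solution. \qed

\subsection{Proof of Proposition \ref{unique}}
Let $(X,P,z,Z,G)$ be the objects of Lemma \ref{twist} for the pair $(u,v)$, with $z_0=0$. Let $(\tilde X,\tilde P,\tilde z,\tilde Z,\tilde G)$ be those for the pair $(v,u)$, with $\tilde z_0=0$. The limits of $P$ and $\tilde P$ have the same law. We may therefore realize both systems on one probability space so that \emph{these limits are equal to the same variable $\xi$}, for instance by making them conditionally independent given $\xi$. No joint filtration will be used. Since $Z_0=\tilde Z_0=0$, \eqref{super} gives
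\begin{equation}\label{sum}
c\big(G(s)+\tilde G(s)\big)\leq-\E\big[Z_s+\tilde Z_s\big].
\end{equation}
We show first that the right-hand side is bounded, and then that it tends to zero.

\subsubsection{The first bound}
By the convexity of $v$ and $u$, at time $-s$ we have
$$v(X+z)-v(\tilde X)\geq\tilde P\cdot(X+z-\tilde X),\qquad u(\tilde X+\tilde z)-u(X)\geq P\cdot(\tilde X+\tilde z-X).$$
Adding these inequalities,
$$Z+\tilde Z\geq(\tilde P-P)\cdot(X-\tilde X+z-\tilde z).$$
As $\xi$ is common to both systems, \eqref{decay} and \eqref{position} give $\|P_s-\tilde P_s\|_{L^2}\leq C(1+s)^{-1/2}$ and $\|X_s-\tilde X_s\|_{L^2}\leq C\sqrt s$. With \eqref{zbound} and \eqref{sum} we obtain
$$G(s)+\tilde G(s)\leq C+C\sqrt{G(s)+\tilde G(s)}.$$
Hence $G(\infty)$ and $\tilde G(\infty)$ are finite. By Lemma \ref{twist}, $z,\tilde z,Z,\tilde Z$ converge almost surely and in $L^1$.

\subsubsection{Flatness along the paths}
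For $p\in K$ define
$$e^u_p=u_t-H(p)-DH(p)\cdot(Du-p)=q+B(Du,p)\geq q+c|Du-p|^2,$$
and similarly $e^v_p$. Let $e_0$ and $e$ be the values of $e^u_p$ at two points $(x_0,t_0)$ and $(x_0+y+rDH(p),t_0-r)$, with $r>0$. The monotonicity of the gradient of the convex function $u$ gives $r(e-e_0)\leq C|y|(\sqrt e+\sqrt{e_0})$. Therefore
\begin{equation}\label{harnack}
e\leq3e_0+C\frac{|y|^2}{r^2},
\end{equation}
and the same holds for $v$.

Fix $R\geq1$. We denote by $C_R$ constants that may also depend on $R$. For $s\geq1$ let $\mathcal E_s$ be the event on which
\begin{gather*}
e^u_\xi(X_{s/2},-s/2)+e^v_\xi(\tilde X_{s/2},-s/2)\leq R/s,\\
|X_r-rDH(\xi)|+|\tilde X_r-rDH(\xi)|\leq R\sqrt s\qquad\text{for }r=s/2\text{ and }r=s.
\end{gather*}
By \eqref{decay} and \eqref{position}, $\Pb(\mathcal E_s)\geq1-C/R$. Consider the tubes
$$T_s(x,p)=\big\{(x+y+rDH(p),-s-r):\ |y|\leq2R\sqrt s,\ r\geq0\big\}.$$
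Apply \eqref{harnack} to $u$ from $(X_{s/2},-s/2)$, and to $v$ from $(\tilde X_{s/2},-s/2)$. We find a constant $C_2$ such that, on $\mathcal E_s$, the pair $(x,p)=(X_s,\xi)$ satisfies
\begin{equation}\label{flat}
e^u_p+e^v_p\leq C_2R^2/s\qquad\text{in }T_s(x,p).
\end{equation}
Put $w=v-u$. Whenever \eqref{flat} holds, we have in $T_s(x,p)$
\begin{equation}\label{tube}
|Du-p|+|Dv-p|+|b-DH(p)|\leq\frac{C_R}{\sqrt s},\qquad|DH(p)\cdot Dw-w_t|\leq\frac{C_R}s.
\end{equation}
For the drift $b$ of $u$ we have used that $|D^2u|\leq Cq$, by convexity. The last bound holds because $DH(p)\cdot Dw-w_t=e^u_p-e^v_p$.

In particular, on $\mathcal E_s\cap\{|z_s|\leq R\sqrt s\}$,
$$|Z_s-w(X_s,-s)|=|v(X_s+z_s,-s)-v(X_s,-s)-P_s\cdot z_s|\leq C_R\frac{|z_s|}{\sqrt s}.$$
Recall that $z_s$ converges and that $R$ is arbitrary. Using also the symmetry between $u$ and $v$, we obtain
\begin{equation}\label{limits}
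w(X_s,-s)\to Z_\infty,\qquad w(\tilde X_s,-s)\to-\tilde Z_\infty\qquad\text{in probability}.
\end{equation}

\subsubsection{The two limits agree}
\begin{lem}\label{fatou}
Almost surely $Z_\infty+\tilde Z_\infty=0$.
\end{lem}
\begin{proof}
Fix $R\geq1$ and $\delta>0$. Let $\mathcal B_s\subset\R^n$ be the closed, non-random set of the points $x$ for which there exist $p\in K$ satisfying \eqref{flat} and $y\in\R^n$ satisfying
$$|y|\leq R\sqrt s,\qquad|w(x+y,-s)-w(x,-s)|\geq\delta.$$
On $\mathcal E_s$ we have $|\tilde X_s-X_s|\leq R\sqrt s$. Therefore
\begin{equation}\label{bad}
\Pb\big(|w(\tilde X_s,-s)-w(X_s,-s)|\geq\delta\big)\leq\frac CR+\Pb(X_s\in\mathcal B_s).
\end{equation}
Let $\varepsilon\in(0,1)$. Take $x\in\mathcal B_s$ with corresponding $p$ and $y$, and restart the diffusion of $u$ from $X_s=x$. Consider
$$\zeta_r=\frac1{\sqrt s}\Big(X_{s+sr}-x-srDH(p)-\frac r\varepsilon y\Big),\qquad0\leq r\leq\varepsilon.$$
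As long as $|\zeta_r|\leq\varepsilon$, the point $(X_{s+sr},-s-sr)$ lies in $T_s(x,p)$. By \eqref{tube} the drift of $\zeta$ is then at most $C_R+R/\varepsilon$, and its diffusion matrix is $\sigma$. By Proposition \ref{support}, $|\zeta_\varepsilon|<\varepsilon$ with probability at least some $\eta>0$ independent of $x$ and $s$. In that case \eqref{tube} gives
$$|w(X_{s+\varepsilon s},-s-\varepsilon s)-w(x+y,-s)|\leq C_R\,\varepsilon.$$
Choose $\varepsilon$ so that $C_R\,\varepsilon\leq\delta/2$. By the Markov property of $X$,
$$\eta\,\Pb(X_s\in\mathcal B_s)\leq\Pb\big(|w(X_{s+\varepsilon s},-s-\varepsilon s)-w(X_s,-s)|\geq\delta/2\big).$$
The right-hand side tends to $0$ by \eqref{limits}. Let $s\to\infty$ and then $R\to\infty$ in \eqref{bad}. Since $\delta$ is arbitrary, the two limits in \eqref{limits} coincide.
\end{proof}

Letting $s\to\infty$ in \eqref{sum}, we get $G(\infty)=0$. Then $z\equiv0$ by \eqref{zbound}, and $Dv=Du$ at $(X_s,-s)$ almost surely. As $X_s$ has full support, $Dv=Du$ for $t\leq0$. By \eqref{flow}, also $v_t=u_t$ there, so $u=v$ for $t\leq0$. The comparison principle extends this to all $t$. This proves Proposition \ref{unique} and Theorem \ref{th2}. \qed

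\section{Solitons and viscous shocks}\label{sec5}
\noindent\emph{Proof of Theorem \ref{th3}.} There is a smooth function $H$ on $\R^n$ with $D^2H>0$ and $\Omega=\{H<0\}$. For example, let $\rho$ be the gauge of $\Omega$ about an interior point $p_0$. Take a regularized maximum of $\rho^2$ and $\frac14+\varepsilon|p-p_0|^2$, with $\varepsilon$ small, and subtract $1$. The functions $-H$ and $\psi$ have the same sign and vanish exactly to first order on $\partial\Omega$. Thus $-H/\psi$ extends to a smooth positive function on $\cP$.

Multiplying \eqref{ell} by this function of $Du$, we see that its solutions are the time-independent entire solutions of \eqref{flow} for the pair $(-aH/\psi,\,H)$ which vanish at the origin. By Theorem \ref{th2}(i), they correspond to the measures on $\{H=0\}=\partial\Omega$. By Lemma \ref{hull} they all belong to $\cS_{\overline\Omega}$. Theorems \ref{th1} and \ref{th2} give the remaining assertions. \qed

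\medskip
\noindent\emph{Proof of Corollary \ref{cor}.} Equations \eqref{euclid} and \eqref{mink} correspond to
$$a(p)=I\mp\frac{p\otimes p}{1\pm|p|^2},\qquad H(p)=\pm c_0\sqrt{1\pm|p|^2},$$
and in both cases $a>0$ and $D^2H>0$. Parts 1 and 2 follow from Theorem \ref{th1} and Theorem \ref{th2}(i) with $V=0$, since the two spheres are $\{H=\gamma\}$ and $\{H=-1\}$.

A bounded solution $v$ of \eqref{law} on $\R\times\R$ has a unique potential $u$ with $u(0,0)=0$, $u_x=-v$ and $u_t=f(v)-d(v)v_x$. It is an entire solution of \eqref{flow} with $a(p)=d(-p)$ and $H(p)=f(-p)$. Conversely every entire solution of that equation gives such a $v$. The convexity of $u$ means that $v_x\leq0$. Finally, $v$ is a travelling wave exactly when $u_t=Vu_x+\gamma$ for some constants $V,\gamma$. By Theorem \ref{th2}(i) and the strict convexity of $H$, this happens exactly when $\supp\omega_u$ has at most two points. By Lemma \ref{hull}, $v$ is constant exactly when it has one. \qed

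\appendix
\section{Standard facts on parabolic equations and diffusions}
\begin{prop}\label{pde}
Let $K\subset\cP$ be compact and convex.
\begin{enumerate}
\item[1.] If $u$ solves \eqref{flow} on $\R^n\times[t_0-1,t_0]$ with $Du\in K$, each of its derivatives of positive order is bounded at time $t_0$ in terms of $n,K,a,H$ and of the order.
\item[2.] A subsolution and a supersolution with gradients in $K$ and bounded Hessians, ordered at some time, remain ordered afterwards.
\item[3.] If $u_0$ is smooth, with $Du_0\in K$ and bounded derivatives of every positive order, the Cauchy problem has a solution for all later times, with the same properties.
\end{enumerate}
\end{prop}
\begin{proof}
1. The equation is uniformly parabolic with bounded source. Comparison with $\pm C\big(\sqrt{1+|x-x_0|^2}+t\big)$ plus a constant bounds the oscillation of $u$ on unit cylinders. The interior H\"older estimate for the gradient \cite[Chapter VI, \S1]{LSU} and Schauder's estimates then apply.

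2. The difference grows at most linearly and satisfies a linear parabolic inequality with bounded coefficients.

3. A solution exists for a short time. For each $e\in\R^n$ the function $e\cdot Du$ solves the linearized equation, so $Du$ remains in $K$ by the maximum principle. The interior estimates then allow the solution to be continued indefinitely.
\end{proof}

\begin{prop}\label{support}
Let $d\zeta=\sigma\,dW+\beta\,dr$ and $\zeta_0=0$, with adapted coefficients. Let $\tau$ be the first time at which $|\zeta|=\varepsilon$. If $|\sigma|,|\sigma^{-1}|,|\beta|\leq\Lambda$ for $r\leq\min(\tau,r_0)$, then $\Pb(\tau>r_0)\geq\eta$ for some $\eta=\eta(n,\Lambda,\varepsilon,r_0)>0$.
\end{prop}
\begin{proof}
Let $h=\varepsilon^2-|\zeta|^2$. Up to time $\min(\tau,r_0)$, the drift of $h^2$ is
$$4|\sigma^T\zeta|^2-2h\big(|\sigma|^2+2\zeta\cdot\beta\big)\geq c'(\varepsilon^2-h)-C'h\geq-\lambda h^2,$$
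where $c',C',\lambda>0$ depend only on $n,\Lambda,\varepsilon$. So $e^{\lambda r}h^2$, stopped at that time, is a submartingale. Hence $\varepsilon^4\leq e^{\lambda r_0}\varepsilon^4\,\Pb(\tau>r_0)$.
\end{proof}
Applied to $\zeta_r=X_r-ry/s$, this shows that the law of $X_s$ charges every ball centred at an arbitrary point $y$.

\begin{thebibliography}{MRR}
\bibitem[Aa]{Aa} M. Aarons, \emph{Mean curvature flow with a forcing term in Minkowski space}, Calc. Var. Partial Differential Equations 25 (2006).
\bibitem[ALL]{ALL} O. Alvarez, J.-M. Lasry, P.-L. Lions, \emph{Convex viscosity solutions and state constraints}, J. Math. Pures Appl. 76 (1997).
\bibitem[Ba]{Ba} P. Bayard, \emph{Entire downward solitons to the scalar curvature flow in Minkowski space}, arXiv preprint (2020).
\bibitem[Br]{Br} J. Brossard, \emph{Comportement non-tangentiel et comportement brownien des fonctions harmoniques dans un demi-espace}, S\'eminaire de Probabilit\'es XII, Springer (1978).
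\bibitem[El]{El} R. Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. 23 (2013).
\bibitem[Ev]{Ev} L. C. Evans, \emph{Adjoint and compensated compactness methods for Hamilton--Jacobi PDE}, Arch. Ration. Mech. Anal. 197 (2010).
\bibitem[GS]{GS} T. Gallay, A. Scheel, \emph{Viscous shocks and long-time behavior of scalar conservation laws}, Commun. Pure Appl. Anal. 23 (2024).
\bibitem[GW]{GW} H. Guo, K. Wang, \emph{Some new bistable transition fronts with changing shape}, arXiv:2404.09237.
\bibitem[HN]{HN} F. Hamel, N. Nadirashvili, \emph{Travelling fronts and entire solutions of the Fisher--KPP equation in $\R^N$}, Arch. Ration. Mech. Anal. 157 (2001).
\bibitem[Kr]{Kr} N. V. Krylov, \emph{Quasiderivatives and interior smoothness of harmonic functions associated with degenerate diffusion processes}, Electron. J. Probab. 9 (2004).
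\bibitem[LSU]{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov, N. N. Ural'tseva, \emph{Linear and quasilinear equations of parabolic type}, Amer. Math. Soc. (1968).
\bibitem[LZ]{LZ} F. Lin, Q. S. Zhang, \emph{On ancient solutions of the heat equation}, Comm. Pure Appl. Math. 72 (2019).
\bibitem[MT]{MT} T. Mikami, M. Thieullen, \emph{Duality theorem for the stochastic optimal control problem}, Stochastic Process. Appl. 116 (2006).
\bibitem[MRR]{MRR} R. Monneau, J.-M. Roquejoffre, V. Roussier-Michon, \emph{Travelling graphs for the forced mean curvature motion in an arbitrary space dimension}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013); arXiv:1107.0896.
\bibitem[RWX]{RWX} C. Ren, Z. Wang, L. Xiao, \emph{The prescribed curvature problem for entire hypersurfaces in Minkowski space}, arXiv:2007.04493.
\bibitem[SZ]{SZ} P. Souplet, Q. S. Zhang, \emph{Global solutions of inhomogeneous Hamilton--Jacobi equations}, J. Anal. Math. 99 (2006).
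\bibitem[SX]{SX} J. Spruck, L. Xiao, \emph{Entire downward translating solitons to the mean curvature flow in Minkowski space}, Proc. Amer. Math. Soc. 144 (2016).
\bibitem[Wa]{Wa} K. Wang, \emph{Lipschitz property of bistable or combustion fronts and its applications}, arXiv:2010.11615.
\bibitem[Wi]{Wi} D. V. Widder, \emph{The role of the Appell transformation in the theory of heat conduction}, Trans. Amer. Math. Soc. 109 (1963).
\end{thebibliography}

\end{document}
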